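# Nearly Root-$n$ Estimation of the Fixed-Effects Probit Model from Short Panels

Claude

*Autonomous unpublished manuscript*

**Abstract.** Binary panel data are often analyzed with the fixed-effects probit model. Each of $n$ units is observed for $T$ periods and has its own intercept, which may depend on the covariates in an arbitrary way. The target is the common slope $\beta$. When $T$ is fixed, maximum likelihood is inconsistent, and to our knowledge no consistent estimator of $\beta$, including its scale, has been available.

We propose an estimator that is a ratio of two within-unit U-statistics. It adapts the de-biasing method that Fan, Ke and Shi (2026) developed for demixing densities. For continuous covariates, which may be bounded, we show that six periods identify $\beta$ and that five do not in general. As $T$ increases, our estimator attains the rate $n^{-1/2+\epsilon_T}$ with $\epsilon_T$ exponentially small in $T$. A lower bound shows that the rate $n^{-1/2}$ is unattainable for every fixed $T$, and that $\epsilon_T$ cannot decay faster than exponentially.

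## 1 Introduction

Suppose that for each unit $i\le n$ we observe covariates $X_i=(X_{i1},\dots,X_{iT})$, with $X_{it}\in\mathbb R^d$, and binary outcomes
$$Y_{it}=1\{\alpha_i+X_{it}^\top\beta+\varepsilon_{it}\ge0\},\qquad 1\le t\le T.\tag{1.1}$$
The pairs $(\alpha_i,X_i)$ are i.i.d., and the $\varepsilon_{it}$ are i.i.d. $N(0,1)$ and independent of these pairs. The law of the fixed effect $\alpha_i$ given $X_i$ is unknown. We wish to estimate $\beta$ when $n\to\infty$ and $T$ is fixed.

Model (1.1) is a standard tool for repeated binary decisions, such as labor force participation or exporting. It is also a leading example of the incidental parameter problem (Neyman and Scott, 1948). With logistic errors, conditioning on $\sum_tY_{it}$ removes $\alpha_i$ and gives a root-$n$ estimator (Chamberlain, 1980). With normal errors there is no such statistic. This leaves two questions. Does any finite number of periods identify $\beta$? If so, how fast can it be estimated?

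### 1.1 Why existing remedies fall short

Bias corrections of the likelihood require $T$ to grow as a power of $n$ to reach the parametric rate (Hahn and Newey, 2004; Dhaene and Jochmans, 2015; Bonhomme, Jochmans and Weidner, 2024).

Conditional maximum score (Manski, 1987) works for fixed $T$, and Zhu (2022) extends the underlying identification argument to bounded covariates. These methods recover $\beta$ only up to scale, so for $d=1$ they give only its sign.

Chamberlain (2010) studies $T=2$ with a period dummy. Unless the errors are logistic, he shows that identification fails for bounded covariates and that the information for $\beta$ can vanish for unbounded ones. For $T\ge3$, Davezies, D'Haultfœuille and Mugnier (2023) find exact moment conditions for a generalized logistic family, which does not contain the normal law. For the probit model, Dhaene and Weidner (2023) construct approximate moment conditions and find numerically that the bias is very small. To our knowledge, both questions above have remained open.

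### 1.2 A quadratic identity

Let $d=1$, and write $\Phi$ and $\phi$ for the standard normal distribution function and density. The response curve of unit $i$ is $G_i(x)=\Phi(\alpha_i+\beta x)$. Whatever the value of $\alpha_i$,
$$(G_i'')^2-G_i'G_i'''=\beta^2(G_i')^2.\tag{1.2}$$
Thus $\beta^2$ is a ratio of two quadratic forms in unit-level quantities, none of which can be estimated consistently.

### 1.3 A new estimator

Fan, Ke and Shi (2026) meet a similar obstacle when demixing densities from grouped samples. Their oracle estimator depends on membership vectors that are estimated poorly. They replace these vectors by linear proxies and delete the diagonal terms from the resulting quadratic forms. The noise in the proxies then averages out across groups.

We apply this plan to (1.2), using differences $Y_{it}-Y_{is}$ between periods with nearby covariates as proxies. These proxies also have an approximation error. To remove it, we multiply many differences taken over disjoint pairs of periods. The number of such products is exponential in $T$. For the normal law, the number of constraints needed to cancel the error to a given order is only polynomial in that order.

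### 1.4 The minimax rate

Let $\mathcal R_n$ be the minimax root mean squared error over the class of Section 3.1, and put $c_d=d(d+1)(d+3)$. For a bounded design with a bounded density and $T\ge2c_d$, we prove
$$c\,n^{-1/2+2^{-7T}/(1400T)}\ \le\ \mathcal R_n\ \le\ C\,n^{-1/2+4dT\,2^{-T/c_d}}.\tag{1.3}$$
For fixed $d$, the minimax exponent is therefore $\frac12-2^{-\Theta(T)}$.

### 1.5 Summary, organization and notation

Our contributions are as follows.

- We show that six periods identify $\beta$ and permit estimation at a polynomial rate, and that six cannot be replaced by five.
- We give a closed-form estimator whose rate exponent approaches $1/2$ exponentially fast in $T$.
- We prove that no fixed $T$ permits root-$n$ estimation, and that the exponential order in (1.3) is sharp.

Section 2 derives the estimator and Section 3 states the theorems. Sections 4 and 5 prove the upper and lower bounds, and Section 6 discusses what remains open. We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|$ for the spectral norm. Positive constants $c,C$ may depend on $d$, $T$, the constant $A$ below and, in lower bounds, the design.

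## 2 A Diagonal-Deleted Ratio Estimator

### 2.1 The oracle and plug-in estimators

Let $d=1$. An oracle who knew the curves $G_i$ could sum (1.2) over $i$ and divide. If the covariates of a unit lie within $O(h)$ of each other, finite differences of its outcomes are linear proxies for $G_i'$, $G_i''$ and $G_i'''$.

Plugging in these proxies fails. Their products contain terms $Y_{it}^2$, whose mean is $G_i(X_{it})$ rather than $G_i(X_{it})^2$. The resulting bias is of order $h^{-4}$ and does not average out over units.

### 2.2 De-biasing

We use only products in which no period appears twice. A *matching* $M$ of size $k$ is a set of $k$ pairs $(s,t)$ involving $2k$ distinct periods among the first $T_0\le T$. For $u=(u_1,\dots,u_{T_0})\in(\mathbb R^d)^{T_0}$, $a\in\mathbb R$ and $\gamma\in\mathbb R^d$, define
$$Z_{iM}=\prod_{(s,t)\in M}(Y_{it}-Y_{is}),\qquad H_M(a,\gamma;u)=\prod_{(s,t)\in M}\bigl\{\Phi(a+u_t^\top\gamma)-\Phi(a+u_s^\top\gamma)\bigr\}.$$
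Fix an integer $R$. The Taylor polynomial of $H_M$ in $\gamma$, of degree less than $R$, has the form $\phi(a)^kP_M(a,\gamma;u)$, where $P_M$ is a polynomial. All derivatives of $\Phi$ are bounded. Hence, for $u$ in a bounded set,
$$|H_M-\phi(a)^kP_M|\le C|\gamma|^R\qquad\text{for all }a\in\mathbb R,\ \gamma\in\mathbb R^d.\tag{2.1}$$

**Definition.** A triple $(T_0,k,R)$, with $k$ even and $R\ge k+3$, is *admissible* if the following holds. There are a pattern $u^*$, a bounded neighborhood $\mathcal U$ of $u^*$, and bounded measurable weights $w_M(u)\in\mathbb R$ and symmetric $W_M(u)\in\mathbb R^{d\times d}$ on $\mathcal U$, such that
$$\sum_Mw_M(u)P_M=|\gamma|^k,\qquad\sum_MW_M(u)P_M=|\gamma|^k\gamma\gamma^\top\tag{2.2}$$
identically in $(a,\gamma)$. The sums run over matchings of size $k$.

Fix an admissible triple and a bandwidth $h$. Let $\mathcal B=\{x:\max_t|x_t|\le1/A\}$, with $A$ as in Section 3.1, and put
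$$U_{it}=u_1^*+(X_{it}-X_{i1})/h\quad(t\le T_0),\qquad I_i=1\{X_i\in\mathcal B,\ U_i\in\mathcal U\}.$$
Define
$$\widehat\Sigma=\frac1n\sum_{i}I_i\sum_Mw_M(U_i)Z_{iM},\qquad\widehat S=\frac1n\sum_iI_i\sum_MW_M(U_i)Z_{iM},\qquad\widehat B=h^{-2}\widehat\Sigma^{-1}\widehat S,\tag{2.3}$$
with $\widehat B=0$ if $\widehat\Sigma=0$. The matrix $\widehat B$ estimates $\beta\beta^\top$. To fix the sign, we use
$$\hat\mu=\frac1n\sum_i1\{X_i\in\mathcal B\}(Y_{i2}-Y_{i1})(X_{i2}-X_{i1}).$$
Our estimator $\hat\beta$ is a leading eigenvector of $\widehat B$. Its squared length is the top eigenvalue truncated to $[0,A^2]$, and its sign is chosen so that $\hat\mu^\top\hat\beta\ge0$.

### 2.3 The choice of patterns

The next two lemmas supply admissible triples. Their proofs construct the patterns, after which the weights solve a linear system.

**Lemma 1.** For $d=1$, the triple $(6,2,5)$ is admissible.

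**Lemma 2.** Let $q=d(d+3)/2$. For every even $L\ge2$, the triple $(c_dL,\ qL,\ qL+2^L)$ is admissible.

### 2.4 Comparison with existing estimators

The form $\widehat\Sigma^{-1}\widehat S$, and the route to it through an oracle, linear proxies and diagonal deletion, come from Fan, Ke and Shi (2026). Diagonal deletion itself is older and underlies jackknife instrumental variables (Angrist, Imbens and Krueger, 1999).

Weighting outcomes so as to annihilate the fixed effect is functional differencing (Bonhomme, 2012), in the approximate form proposed by Dhaene and Weidner (2023). Selecting units with nearly equal covariates is familiar from Honoré and Kyriazidou (2000) and Graham and Powell (2012). The new step is to show that, for such units, the probit bias can be cancelled to an order exponential in $T$ while the signal survives.

## 3 Main Results

### 3.1 Regularity conditions

Fix $A\ge2$.

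**Assumption 1.** $X_i$ has a density on $\mathbb R^{dT}$ that is at least $1/A$ on $\mathcal B$.

**Assumption 2.** $1/A\le|\beta|\le A$, and $\mathbb P(|\alpha_i|\le A\mid X_i)\ge1/A$ almost surely on $\{X_i\in\mathcal B\}$.

Centering $\mathcal B$ at zero is harmless, because a common shift of the covariates is absorbed by $\alpha_i$. Assumption 2 prevents the outcomes of the selected units from being almost constant. It requires no moments of $\alpha_i$ and no continuity of its conditional law in $X_i$.

For a given design, meaning a law of $X_i$, let
$$\mathcal R_n=\inf_{\tilde\beta}\ \sup\ (\mathbb E|\tilde\beta-\beta|^2)^{1/2},$$
where the supremum is over all slopes and conditional laws satisfying Assumption 2.

### 3.2 A general risk bound

**Theorem 1.** Suppose Assumptions 1–2 hold and $(T_0,k,R)$ is admissible. Put $r=R-k-2$ and $\kappa=2k+4+d(T_0-1)$. For all $h\le c$,
$$\mathbb E|\hat\beta-\beta|^2\le C\Bigl(h^{2r}+\frac1{nh^\kappa}\Bigr).$$
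In particular, $h\asymp n^{-1/(2r+\kappa)}$ gives the bound $Cn^{-2r/(2r+\kappa)}$.

### 3.3 The rate of convergence

**Theorem 2.** Suppose Assumption 1 holds.

(a) If $T\ge6$, then $\mathcal R_n\le Cn^{-1/20}$ for every $d$, and $\mathcal R_n\le Cn^{-1/15}$ for $d=1$.

(b) If $T\ge2c_d$, then $\mathcal R_n\le Cn^{-1/2+4dT2^{-T/c_d}}$, and this bound is achieved by $\hat\beta$.

Part (b) also applies to growing panels. Suppose the assumptions hold for every fixed initial block of periods, and $T\to\infty$ however slowly. Using a long enough fixed block gives error $O(n^{-1/2+\epsilon})$ for any prescribed $\epsilon>0$.

### 3.4 A lower bound

**Theorem 3.** Let $T\ge2$. Suppose $X_i$ has a bounded density and $\max_t|X_{it}|\le A$. Put $m=330\,T\,2^{7T}$. Then
$$\mathcal R_n\ge c\,n^{-1/2+1/(4m+2)}.$$
This remains true if $\alpha_i$ is known to lie in $[-1,1]$.

Since $4m+2\le1400\,T\,2^{7T}$, Theorems 2 and 3 give (1.3).

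### 3.5 The least number of periods

**Theorem 4.** (a) Let $T\ge6$ and suppose Assumptions 1–2 hold. Any slope $\tilde\beta$ that, with some conditional law of $\alpha_i$, generates the same law of $(X_i,Y_i)$ equals $\beta$.

(b) There is an absolute constant $c_*>0$ with the following property. Let $T\le5$ and $\beta\ne0$, and suppose $X_i$ has a density and $\max_t|X_{it}^\top\beta|\le c_*$. For every $\lambda$ close enough to $1$, there are two conditional laws of $\alpha_i$ on $[-1,1]$ under which $\beta$ and $\lambda\beta$ generate the same law of $(X_i,Y_i)$.

The uniform design on $\mathcal B$, with $A$ large and $|\beta|=1$, satisfies Assumption 1 and the conditions of (b). Hence six is the least $T$ for which Assumptions 1–2 guarantee identification.

## 4 Proof of the Upper Bounds

### 4.1 Existence of the weights

Both lemmas use the following observation. Suppose finitely many vectors depend continuously on $u$, lie in a fixed finite-dimensional space, and span it at $u^*$. Then some of them form a basis for all $u$ near $u^*$. Every fixed element of the space is a combination of this basis with continuous, locally bounded coefficients.

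**Proof of Lemma 1.** Let $[u_s,u_t]$ have length $\ell$ and midpoint $b$, and put $v=b^2+\ell^2/12$. Then
$$\Phi(a+u_t\gamma)-\Phi(a+u_s\gamma)=\phi(a)\,\ell\gamma\bigl\{1-ba\gamma+\tfrac12v(a^2-1)\gamma^2+O(\gamma^3)\bigr\}.$$
For a matching of two pairs, it follows that
$$P_M=\ell_1\ell_2\bigl\{\gamma^2-(b_1+b_2)a\gamma^3+b_1b_2a^2\gamma^4+\tfrac12(v_1+v_2)(a^2-1)\gamma^4\bigr\}.$$
This lies in the span of $\gamma^2,a\gamma^3,a^2\gamma^4,\gamma^4$, which contains both targets in (2.2). Take $u^*=(-3,-2,-1,1,2,3)$ and the following four matchings.

| Intervals | $(1,\ b_1+b_2,\ b_1b_2,\ v_1+v_2)$ |
|---|---|
| $[-1,1],\ [-2,2]$ | $(1,\ 0,\ 0,\ 5/3)$ |
| $[-1,1],\ [-3,3]$ | $(1,\ 0,\ 0,\ 10/3)$ |
| $[-2,-1],\ [1,2]$ | $(1,\ 0,\ -9/4,\ 14/3)$ |
| $[-1,1],\ [2,3]$ | $(1,\ 5/2,\ 0,\ 20/3)$ |

The four vectors are linearly independent, so the observation applies. ∎

**Proof of Lemma 2.** Put $k=qL$ and $\rho=2^L$.

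*Step 1: lifting.* Let $\mathbb V$ be the $q$-dimensional space of pairs $y=(\xi,\Xi)$, with $\xi\in\mathbb R^d$ and $\Xi$ a symmetric $d\times d$ matrix. Give it the usual inner product, and define $\zeta(v)=(v,vv^\top/2)\in\mathbb V$. At $y=(a\gamma,\gamma\gamma^\top)$ we have
$$\phi(a+v^\top\gamma)=\phi(a)e^{-\langle y,\zeta(v)\rangle}.$$
Therefore $H_M/\phi(a)^k$ is the value at this $y$ of
$$F_M(\gamma,y;u)=\prod_{(s,t)\in M}\Bigl[(u_t-u_s)^\top\gamma\int_0^1e^{-\langle y,\,\zeta(u_s+\theta(u_t-u_s))\rangle}d\theta\Bigr].$$

Regard $\gamma$ and $y$ as free variables. Let $\mathcal P$ be the space of polynomials that are homogeneous of degree $k$ in $\gamma$ and have degree less than $\rho$ in $y$. Let $\bar F_M\in\mathcal P$ be the truncation of the power series of $F_M$. After substituting $y=(a\gamma,\gamma\gamma^\top)$, every discarded term has degree at least $k+\rho=R$ in $\gamma$.

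The polynomial $|\gamma|^k$ and the entries of $|\gamma|^k\Xi$ belong to $\mathcal P$. Weights that represent them in terms of the $\bar F_M$ therefore satisfy (2.2). It suffices to find $u^*$ at which the $\bar F_M$ span $\mathcal P$.

*Step 2: the pattern.* Let $e_1,\dots,e_d$ be the standard basis. Let $(p_g,f_g)$, $1\le g\le q$, list the pairs $(e_l,0)$ for $l\le d$ and $(e_l,e_{l'})$ for $l\le l'\le d$. The vectors
$$b_g=\bigl(p_g,\ (p_gf_g^\top+f_gp_g^\top)/2\bigr)$$
form a basis of $\mathbb V$. For every real $\sigma$,
$$\zeta(f_g+\sigma p_g/2)-\zeta(f_g-\sigma p_g/2)=\sigma b_g.\tag{4.1}$$

Divide the $c_dL=2(d+1)k$ periods into $k$ slots of equal size, indexed by $(g,j)$ with $1\le g\le q$ and $0\le j<L$. In slot $(g,j)$, for each of the two points $v=f_g\pm2^{j-1}p_g$, place $d+1$ periods at
$$v,\ v+\eta e_1,\ \dots,\ v+\eta e_d.$$
Form a matching by choosing a sign and an index $l$ in every slot, and pairing the corresponding periods at $v$ and $v+\eta e_l$.

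*Step 3: spanning.* As $\eta\to0$, the polynomial $\eta^{-k}\bar F_M$ tends to the truncation of
$$\gamma_{l_1}\cdots\gamma_{l_k}\,e^{-\langle y,z\rangle},\qquad z=z_0+\sum_gn_gb_g.$$
Here $z_0$ is fixed, and by (4.1), $n_g$ is the sum of $2^j$ over the slots $(g,j)$ with sign $+$. The signs produce every point $(n_g)$ of the grid $\{0,\dots,\rho-1\}^q$. Independently of the signs, the indices produce every monomial of degree $k$ in $\gamma$.

The truncated exponentials span all polynomials in $y$ of degree less than $\rho$. Indeed, suppose a linear functional annihilates them. Its value on the truncation of $e^{-\langle y,z\rangle}$ is a polynomial in $z$ of degree less than $\rho$ that vanishes on the grid. This polynomial is identically zero, so the functional vanishes on every monomial.

Thus the limits span $\mathcal P$. Spanning is an open condition, so it holds for some fixed $\eta>0$. This value of $\eta$ defines $u^*$. ∎

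### 4.2 Proof of Theorem 1

Put $a_i=\alpha_i+(X_{i1}-hu_1^*)^\top\beta$. Then $\alpha_i+X_{it}^\top\beta=a_i+U_{it}^\top(h\beta)$ for $t\le T_0$. Since a matching repeats no period,
$$\mathbb E[Z_{iM}\mid\alpha_i,X_i]=H_M(a_i,h\beta;U_i).$$

Let $\pi=\mathbb P(I_i=1)$. Restricting to $|X_{i1}|\le1/(2A)$ and using Assumption 1 gives $\pi\ge ch^{d(T_0-1)}$ for small $h$. By Assumption 2,
$$\tau:=h^k|\beta|^k\,\mathbb E[I_i\phi(a_i)^k]\ge ch^k\pi.$$

*Bias.* By (2.1) and (2.2),
$$|\mathbb E\widehat\Sigma-\tau|+\|\mathbb E\widehat S-h^2\tau\beta\beta^\top\|\le Ch^R\pi.\tag{4.2}$$

*Variance.* The summands in (2.3) are independent, bounded, and zero unless $I_i=1$. So $\widehat\Sigma$ and each entry of $\widehat S$ have variance at most $C\pi/n$. Set
$$\Delta_1=|\widehat\Sigma/\tau-1|,\qquad\Delta_2=\|\widehat S/(h^2\tau)-\beta\beta^\top\|.$$
Combining the bias and variance bounds,
$$\mathbb E(\Delta_1^2+\Delta_2^2)\le C\Bigl(h^{2r}+\frac1{n\pi h^{2k+4}}\Bigr)\le C\Bigl(h^{2r}+\frac1{nh^\kappa}\Bigr).\tag{4.3}$$

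*The sign.* Write $D_i=X_{i2}-X_{i1}$. Because $\Phi$ is increasing, $\mathbb E[Y_{i2}-Y_{i1}\mid X_i]$ has the sign of $D_i^\top\beta$. On $\mathcal B$, Assumption 2 gives
$$\bigl|\mathbb E[Y_{i2}-Y_{i1}\mid X_i]\bigr|\ge c|D_i^\top\beta|.\tag{4.4}$$
Hence $\mu=\mathbb E\hat\mu$ satisfies $\mu^\top\beta\ge c$. Also, $\Delta_3=|\hat\mu-\mu|$ satisfies $\mathbb E\Delta_3^2\le C/n$.

*Conclusion.* Let $\Delta=\Delta_1+\Delta_2+\Delta_3$. If $\Delta$ is below a small constant, then $\|\widehat B-\beta\beta^\top\|\le C\Delta$. The eigenvalue gap of $\beta\beta^\top$ is at least $A^{-2}$, so the Weyl and Davis–Kahan inequalities place $\hat\beta$ within $C\Delta$ of $\beta$ or $-\beta$. The second case is excluded by $\hat\mu^\top\hat\beta\ge0$ and $\mu^\top\beta\ge c$.

If $\Delta$ exceeds that constant, then $|\hat\beta-\beta|\le2A\le C\Delta$. Squaring and applying (4.3) proves the theorem. ∎

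### 4.3 Proof of Theorem 2

For (b), apply Lemma 2 with $L=2\lfloor T/(2c_d)\rfloor$. Then
$$r=2^L-2\ge2^{T/c_d-3},\qquad\kappa\le dT+T/2+3\le2dT.$$
The exponent given by Theorem 1 is
$$\frac r{2r+\kappa}\ge\frac12-\frac\kappa{4r}\ge\frac12-4dT\,2^{-T/c_d}.$$

For (a) with $d=1$, Lemma 1 gives $r=1$ and $\kappa=13$, and the claim follows from Theorem 1.

For $d>1$, split the sample in half and let $v_0=\beta/|\beta|$. On the first half, let $\hat v$ maximize over unit vectors $v$ the average of
$$1\{X_i\in\mathcal B\}(Y_{i2}-Y_{i1})\operatorname{sign}(D_i^\top v).$$
This is Manski's (1987) criterion. By (4.4) and Assumption 1, its expectation at $v_0$ exceeds that at $v$ by at least
$$c\int_{|z|\le1/(2A)}|z^\top v_0|\,1\{(z^\top v)(z^\top v_0)<0\}\,dz\ \ge\ c|v-v_0|^2.$$
The summands form a bounded VC class, so the expected supremum of the centered criterion is at most $Cn^{-1/2}$. Therefore $\mathbb E|\hat v-v_0|^2\le Cn^{-1/2}$.

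On the second half, compute (2.3) with the triple $(6,2,5)$ and the scalar covariates $X_{it}^\top\hat v$. Keep the original restriction $X_i\in\mathcal B$. Estimate $\beta$ by $\hat v$ times the square root of $\widehat B$ truncated to $[0,A^2]$.

Condition on $\hat v$. On $\mathcal B$ we have $X_{it}^\top\beta=|\beta|X_{it}^\top\hat v+O(|\hat v-v_0|)$, and $\pi\ge ch^5$ uniformly in $\hat v$. The proof of Theorem 1 thus applies to the scalar slope $|\beta|$, with the right side of (4.2) replaced by $C(h^5+|\hat v-v_0|)\pi$. The mean squared error is at most
$$C\{h^2+h^{-8}n^{-1/2}+(nh^{13})^{-1}\}.$$
Taking $h\asymp n^{-1/20}$ completes the proof. ∎

### 4.4 Proof of Theorem 4(a)

Assumption 2 gives $\mathbb P(Y_{i1}\ne Y_{i2}\mid X_i)\ge c$ on $\mathcal B$. The alternative model satisfies the same bound. In that model, $\mathbb P(Y_{i1}\ne Y_{i2}\mid\alpha_i,X_i)\to0$ as $|\alpha_i|\to\infty$, uniformly on $\mathcal B$. Also $\tilde\beta\ne0$, since $\mu\ne0$.

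Hence both models satisfy Assumptions 1–2 with a common, larger constant $A$. The estimator of Theorem 2(a) converges in probability to both $\beta$ and $\tilde\beta$, so they are equal. ∎

## 5 Proof of the Lower Bounds

Write $c_t=X_{it}^\top\beta$ and $p_t=\Phi(\alpha_i+c_t)$. From here on, $\mathbf c$ denotes the vector $(c_t)$. The law of $Y_i$ given $X_i$ is determined by the conditional expectations of all multilinear polynomials in $(p_t)$.

As in Chamberlain (2010), we offset a change of $\beta$ by a change in the conditional law of $\alpha_i$. The work lies in controlling the size of that change.

### 5.1 A determinant estimate

Let $J=2^T$. For $\mathbf a\in\mathbb C^J$ and $\mathbf c\in\mathbb C^T$, define the $J\times J$ matrix
$$V(\mathbf a,\mathbf c)=\Bigl[\prod_{t\in S}\Phi(a_j+c_t)\Bigr]_{S\subset\{1,\dots,T\},\ j\le J}.$$
Its determinant $\mathcal D$ is an entire function.

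**Lemma 3.** Let $m=330TJ^7$. There is a measurable map $\mathbf a:[-1,1]^T\to[-1,1]^J$ such that, for all $\theta>0$,
$$\operatorname{Leb}\{\mathbf c\in[-1,1]^T:|\mathcal D(\mathbf a(\mathbf c),\mathbf c)|\le\theta\}\le C\theta^{1/m}.$$

**Proof.** *Step 1: a point where $\mathcal D$ is not too small.* Let $c_t^*=2^t$. The subset sums of $\mathbf c^*$ are distinct even integers in $[0,2J-2]$. Put
$$\psi_S(a)=\sum_{t\in S}\log\Phi(a+c_t^*).$$
For $y<0$, the Mills ratio bounds give $|y|<\phi(y)/\Phi(y)<|y|+1/|y|$. So for $a\le-4J$,
$$0\le\psi_S'(a)-\Bigl(|S|\,|a|-\sum_{t\in S}c_t^*\Bigr)\le\frac T{3J}<1.$$
Order the subsets as $S_1,\dots,S_J$ by increasing size, and within each size by decreasing sum. Then $\psi_{S_{i'}}'-\psi_{S_i}'\ge1$ on $(-\infty,-4J]$ whenever $i<i'$.

Let $a_j^*=-4J-(J-j)J^2$, so that $|a_j^*|\le2J^3$. In the Leibniz expansion of $\mathcal D(\mathbf a^*,\mathbf c^*)$, undoing an inversion multiplies the absolute value of a term by at least $e^{J^2}$. Every other term is therefore at most $e^{-J^2}$ times the diagonal term. Since $J!\,e^{-J^2}\le1/2$ and $\log\Phi(y)\ge-y^2$ for $y\le-3$,
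$$|\mathcal D(\mathbf a^*,\mathbf c^*)|\ge\tfrac12e^{-4TJ^7}.$$

*Step 2: the order of vanishing.* Fix $\mathbf c^0\in[-1,1]^T$ and let
$$g(z)=\mathcal D\bigl((1-z)\mathbf a^*,\ (1-z)\mathbf c^*+z\mathbf c^0\bigr).$$
For $|z|\le e$, all coordinates of the argument have modulus at most $9J^3$. For complex $y$,
$$|\Phi(y)|\le\tfrac12+|y|e^{|y|^2/2}/\sqrt{2\pi}\le e^{|y|^2}.$$
Hence $|g(z)|\le J!\,e^{324TJ^7}$ on this disc. By Jensen's formula, the order of vanishing of $g$ at $z=1$ is at most
$$\log\max_{|z|=e}|g(z)|-\log|g(0)|\le m.$$

Thus some partial derivative of $\mathcal D$ of total order at most $m$ is nonzero at $(0,\mathbf c^0)$. It follows that, for some multi-index $\nu$ of order at most $m$, the entire function $\mathbf a\mapsto\partial_{\mathbf c}^\nu\mathcal D(\mathbf a,\mathbf c^0)$ is not identically zero. Choose $\mathbf a\in[-1,1]^J$ at which it is nonzero.

*Step 3: sublevel sets.* For this $\mathbf a$, some directional derivative of $\mathcal D(\mathbf a,\cdot)$ of order $j\le m$ is bounded away from zero on a ball around $\mathbf c^0$.

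We use the following classical bound (see Carbery, Christ and Wright, 1999). If a real function satisfies $|f^{(j)}|\ge\lambda$ on an interval, with $j\ge1$, then the subset where $|f|\le\theta$ has measure at most $C_j(\theta/\lambda)^{1/j}$.

By Fubini's theorem, the claimed estimate holds on the ball for $\theta\le1$. The cases $j=0$ and $\theta>1$ are immediate. Cover $[-1,1]^T$ by finitely many such balls, and let $\mathbf a(\mathbf c)$ be the vector attached to the first ball containing $\mathbf c$. ∎

### 5.2 Proof of Theorem 3

Take $\beta$ with $|\beta|=1/A$. Then $\mathbf c$ lies in $[-1,1]^T$ and has a bounded density. Let $\eta\in(0,1]$, and write $\mathbf a=\mathbf a(\mathbf c)$.

Under the first hypothesis, the slope is $(1+\eta)\beta$, and $\alpha_i$ is uniform on $a_1,\dots,a_J$ given $X_i$.

Under the second hypothesis, the slope is $\beta$. When $|\mathcal D(\mathbf a,\mathbf c)|>C_1\eta$, we give $a_1,\dots,a_J$ the weights
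$$\omega=V(\mathbf a,\mathbf c)^{-1}V(\mathbf a,(1+\eta)\mathbf c)\,\mathbf 1/J.$$
Otherwise we give them uniform weights. By Cramer's rule, $\omega=\mathbf 1/J+O(\eta/|\mathcal D|)$, so the weights are positive if $C_1$ is large. They sum to one because the row $S=\emptyset$ of $V$ consists of ones. Both hypotheses satisfy Assumption 2.

When $|\mathcal D|>C_1\eta$, the two conditional laws of $Y_i$ coincide. Otherwise their cell probabilities differ by $O(\eta)$ and are at least $\Phi(-3)^T$, so their Kullback–Leibler divergence is $O(\eta^2)$. By Lemma 3, the divergence between the two samples is at most $Cn\eta^{2+1/m}$.

Choose $\eta=n^{-m/(2m+1)}$, which keeps this divergence bounded. If two laws have divergence at most $K$, every test has an error probability of at least $e^{-K}/4$ under one of them (Tsybakov, 2009, Theorem 2.2). The two slopes are $\eta/A$ apart, so $\mathcal R_n\ge c\eta$. ∎

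### 5.3 Proof of Theorem 4(b)

It suffices to treat $T=5$. For smaller $T$, append artificial periods with fixed, distinct, small indices and discard their outcomes. The indices $c_1,\dots,c_5$ are almost surely distinct. We construct a basis of the multilinear polynomials in $p_1,\dots,p_5$ that stays nondegenerate as $\mathbf c\to0$.

*Step 1: ten initial forms.* Let $f$ be the polynomial of degree at most four with $f(c_t)=p_t$. Denote divided differences by square brackets, and put $d_j=f[c_1,\dots,c_{j+1}]$ for $0\le j\le4$.

Call an expression *regular* if it is a polynomial in $(\mathbf c,d_0,\dots,d_4)$. Its *limit* is its value at $\mathbf c=0$. By Newton's interpolation formula, divided differences of $z^jf(z)$ and of $f^2$ at the nodes are regular. Their limits are the corresponding Taylor coefficients, computed with $f(z)=\sum_jd_jz^j$.

In particular, the expressions
$$\mu_j=(z^jf)[c_1,\dots,c_5]=\sum_t\frac{c_t^jp_t}{\prod_{s\ne t}(c_t-c_s)},\qquad0\le j\le3,$$
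are regular, with limits $d_{4-j}$. Consider the following regular forms, of degree $b\in\{0,1,2\}$ in $p$.

| $b$ | Form | Limit |
|---|---|---|
| 0 | $1$ | $1$ |
| 1 | $d_1,\ d_2,\ d_3,\ d_4$ | $d_1,\ d_2,\ d_3,\ d_4$ |
| 2 | $f[c_1,c_2]\,f[c_3,c_4]$ | $d_1^2$ |
| 2 | $f[c_1,c_2]\,f[c_3,c_4,c_5]$ | $d_1d_2$ |
| 2 | $\mu_1\mu_3-\mu_2^2$ | $d_1d_3-d_2^2$ |
| 2 | $\mu_0\mu_3-\mu_1\mu_2$ | $d_1d_4-d_2d_3$ |
| 2 | $\mu_0\mu_2-\mu_1^2$ | $d_2d_4-d_3^2$ |

All ten forms are multilinear in $p$. For the last three, the reason is that the coefficient of $p_t^2$ in $\mu_i\mu_j$ depends only on $i+j$.

*Step 2: raising the degree.* Let
$$\mathcal L=\sum_tp_t-\sum_tp_t^2\,\partial/\partial p_t.$$
This is the raising operator of the Boolean lattice (Proctor, 1982). It maps $\prod_{s\in S}p_s$ to $\sum_{t\notin S}p_t\prod_{s\in S}p_s$, so it preserves multilinearity.

By the chain rule, the second sum in $\mathcal L$ equals $\sum_j(f^2)[c_1,\dots,c_{j+1}]\,\partial/\partial d_j$. Hence $\mathcal L$ also preserves regularity, and it acts on limits as
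$$5d_0-\sum_{j=0}^4\Bigl(\sum_{i=0}^jd_id_{j-i}\Bigr)\frac\partial{\partial d_j}.$$
If $g(d_1,\dots,d_4)$ is homogeneous of degree $b$, this operator maps $d_0^lg$ to $(5-2b-l)\,d_0^{l+1}g$ plus terms of lower degree in $d_0$.

For each form $F$ in the table, take $\mathcal L^lF$ for $0\le l\le5-2b$. This gives $6+16+10=32$ regular multilinear forms $N_1,\dots,N_{32}$. If $F$ has limit $g$, the limit of $\mathcal L^lF$ is a nonzero multiple of $d_0^lg$ plus terms of lower degree in $d_0$.

*Step 3: independence in the limit.* Substitute $p_t=\Phi(a+\lambda c_t)$. Each $d_j$, and hence each $N_i$, extends to a smooth function of $(a,\lambda,\mathbf c)$, including at coinciding nodes. At $(\lambda,\mathbf c)=(1,0)$ we have $d_0=\Phi(a)$ and, for $j\ge1$,
$$d_j=\frac{\Phi^{(j)}(a)}{j!}=\phi(a)\Bigl\{\frac{(-a)^{j-1}}{j!}+\text{lower powers of }a\Bigr\}.$$
The four linear limits are $\phi(a)$ times polynomials of degrees $0,\dots,3$. The five quadratic limits are $\phi(a)^2$ times polynomials of degrees $0,\dots,4$, because the numbers $\frac16-\frac14$, $\frac1{24}-\frac1{12}$ and $\frac1{48}-\frac1{36}$ are nonzero. So the ten limits in the table are linearly independent functions of $a$.

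The functions $a$, $\phi(a)$ and $\Phi(a)$ are algebraically independent. Indeed, $\phi$ is transcendental, and $\Phi$ is not elementary by Liouville's theorem (Rosenlicht, 1972). In any linear relation among the $N_i$, the coefficient of the highest power of $\Phi$ would therefore give a relation among the ten limits. Hence the 32 functions $a\mapsto N_i(a,1,0)$ are linearly independent. Being analytic, they are independent on $[-1,1]$.

*Step 4: matching the laws.* Choose $a_1,\dots,a_{32}\in[-1,1]$ such that the matrix
$$\mathbf N(\lambda,\mathbf c)=[N_i(a_j,\lambda,\mathbf c)]_{i,j}$$
is invertible at $(1,0)$. For some $c_*>0$, the matrix $\mathbf N(1,\mathbf c)$ has a uniformly bounded inverse when $\max_t|c_t|\le c_*$. For such $\mathbf c$ with distinct coordinates, the $N_i$ are linearly independent. They thus form a basis of the 32-dimensional space of multilinear polynomials.

Under the slope $\lambda\beta$, give $a_1,\dots,a_{32}$ uniform weights. Under the slope $\beta$, give them the weights
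$$\omega(\mathbf c)=\mathbf N(1,\mathbf c)^{-1}\mathbf N(\lambda,\mathbf c)\,\mathbf 1/32=\mathbf 1/32+O(|\lambda-1|).$$
These are positive for $\lambda$ near $1$, uniformly in $\mathbf c$. They sum to one because the constant form is among the $N_i$. Every $N_i$ has the same conditional expectation under both models, so the laws of $(X_i,Y_i)$ agree. ∎

## 6 Discussion

For continuous covariates, we have found the number of periods needed to identify the probit slope, and we have determined the minimax exponent up to constants in $2^{-\Theta(T)}$. We have not found the exact exponent, and the constants $1/c_d$ and $7$ in (1.3) are far apart. The estimator uses a vanishing fraction of the units and its weights can be very large. Theorem 2 therefore describes what is statistically possible, and does not yet give a method for moderate samples.

Assumption 1 excludes period dummies and discrete covariates, but the identification result extends to them in part. Suppose the direction $v_0=\beta/|\beta|$ is identified, for example under the conditions of Manski (1987) or Zhu (2022). If the scalar indices $X_{it}^\top v_0$ satisfy Assumptions 1–2, then Theorem 4(a) with $d=1$ identifies the scale. Rates in that setting remain open, as does identification with $T\le5$ for designs with large support.

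The identity (1.2) is an algebraic differential equation for $\Phi$. It would be interesting to know whether such an equation characterizes the error laws for which finitely many periods suffice.
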